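\documentclass{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\theoremstyle{plain}
\newtheorem{alphathm}{Theorem}
\renewcommand{\thealphathm}{\Alph{alphathm}}
\newtheorem{alphacor}[alphathm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\eps{\varepsilon}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\PP{\mathbb{P}}
\newcommand\MM{\mathbb{M}}
\newcommand\cA{\mathcal{A}}
\newcommand\cB{\mathcal{B}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
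\newcommand\cM{\mathcal{M}}
\newcommand\cN{\mathcal{N}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cT{\mathcal{T}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\bx{\mathbf{x}}
\newcommand\by{\mathbf{y}}
\newcommand\bp{\mathbf{p}}
\newcommand\bX{\mathbf{X}}
\newcommand\bB{\mathbf{B}}
\newcommand\bG{\mathbf{G}}
\newcommand\op{\mathrm{op}}
\DeclareMathOperator{\Tr}{Tr}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\begin{document}

\title{The Peterson--Thom Conjecture in Free Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Peterson--Thom theorem from free group factors to all free products of Connes-embeddable tracial von Neumann algebras with separable predual, allowing amalgamation over a finite-dimensional subalgebra. We show that a subalgebra of $1$-bounded entropy zero is amenable unless one of its corners intertwines into a free factor. It follows that two amenable subalgebras with diffuse intersection generate an amenable algebra, provided that one of them intertwines into no free factor, and that the Peterson--Thom property passes from $\mathrm{II}_1$ factors to their free products. The free factors need not be exact or admit strongly convergent matrix models. The proof uses concentration of measure to collapse the microstates of the subalgebra, and then locates the subalgebra by a ping-pong argument in the resulting bimodule.
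\end{abstract}

\maketitle

\section*{Introduction}

Popa's proof that the generator MASA of a free group factor is maximal amenable \cite{Popa1983} began a long study of the position of amenable subalgebras in free products. Peterson and Thom \cite{PT} conjectured that in a free group factor, any two amenable subalgebras with diffuse intersection generate an amenable algebra. We call this statement, for a general tracial von Neumann algebra, the \emph{Peterson--Thom property}. Hayes, Jekel, Nelson, and Sinclair \cite{HJNS} discovered that exponential concentration of measure forces the microstates of a subalgebra with $1$-bounded entropy zero to collapse to a point. Hayes \cite{HayesPT} used this collapse to reduce the conjecture to a strong convergence problem for tensor products of random matrices, which was solved by Belinschi and Capitaine \cite{BC} and by Bordenave and Collins \cite{BoC}. The outcome is that a subalgebra of a free group factor has entropy zero exactly when it is amenable.

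In a general free product this equivalence fails, because the free factors may contain nonamenable algebras of entropy zero. The natural question is whether that is the only way it can fail. The theorem of \cite{HJNS} treats the subalgebras that meet a free factor diffusely, and gives no information on subalgebras in general position. In this paper, we answer the question affirmatively.

We write $\cQ\leq\cM$ for a unital von Neumann subalgebra, $h(\cQ:\cM)$ for its $1$-bounded entropy in the presence of $\cM$, and $\prec$ for Popa's intertwining relation inside $\cM$. All tracial algebras have separable predual, and \emph{embeddable} means tracially embeddable into $\cR^\omega$.

\begin{alphathm}\label{thm:main}
Let $(\cM_i)_{i\in I}$ be a countable family of embeddable tracial $\mathrm{W}^*$-algebras with a common finite-dimensional subalgebra $\cD$ on which their traces agree. Let $\cM$ be their free product with amalgamation over $\cD$. Suppose that $\cQ\leq\cM$ is diffuse and $h(\cQ:\cM)=0$. Then for every nonzero projection $e\in\cQ'\cap\cM$, either $\cQ e$ has a nonzero amenable direct summand, or $\cQ e\prec\cM_i$ for some $i$.

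In particular, if $\cQ\leq\cM$ and $\cQ\nprec\cM_i$ for all $i$, then $h(\cQ:\cM)=0$ if and only if $\cQ$ is amenable.
\end{alphathm}

Since entropy zero is preserved by joins over diffuse intersections, we obtain the Peterson--Thom conjecture for free products.

\begin{alphacor}\label{cor:PT}
Let $\cM$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item Let $\cQ_1,\cQ_2\leq\cM$ be amenable with diffuse intersection. If $\cQ_1\nprec\cM_i$ for all $i$, then $\cQ_1\vee\cQ_2$ is amenable.
\item Suppose that each $\cM_i$ is amenable or is a $\mathrm{II}_1$ factor with the Peterson--Thom property. Then $\cM$ has the Peterson--Thom property.
\end{enumerate}
\end{alphacor}

To our knowledge, these statements were previously available only in cases that reduce to interpolated free group factors \cite{HayesPT,HJK}. They are new, for example, for $L(\mathrm{SL}_3(\Z)*\Z)$. Ariza Mej\'ia, Chifan, Fern\'andez Quero, and Ioana have conjectured the Peterson--Thom property for all hyperbolic groups \cite[Conjecture 5.7]{ACFI}. By Grushko's theorem and Corollary \ref{cor:PT}(2), a torsion-free hyperlinear hyperbolic group satisfies their conjecture if and only if its one-ended free factors do.

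Our method has limitations. It says nothing about one-ended groups, and we do not know whether Corollary \ref{cor:PT} holds without embeddability. Some restriction on $\cD$ is necessary: in \S\ref{subsec:diffuse} we show that Corollary \ref{cor:PT}(1) fails for a diffuse abelian $\cD$.

Dichotomies of the shape of Theorem \ref{thm:main} are familiar from deformation/rigidity theory and from $\mathrm{C}^*$-algebraic boundary methods. They are known for rigid subalgebras \cite{IPP}, for algebras with large commutant \cite{Ozawa,Peterson,CH}, and for normalizers of amenable subalgebras \cite{Ioana,Vaes}. Amenable algebras that meet a free factor diffusely are treated in \cite{Houdayer,BH}. Those results need no embeddability, but each concerns one particular source of rigidity. Entropy zero, by contrast, survives arbitrary iteration of joins over diffuse intersections, weak forms of the normalizer, and increasing unions. The following Kurosh-type statement applies to every algebra built from a diffuse amenable one by these operations.

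\begin{alphacor}\label{cor:Kurosh}
In Theorem \ref{thm:main}, suppose that every $\cM_i$ is a $\mathrm{II}_1$ factor. Then there are projections $z_0$ and $(z_i)_{i\in I}$ in $\cQ'\cap\cM$ with sum $1$, and unitaries $u_i\in\cM$, such that $\cQ z_0$ is amenable and $u_i^*\cQ z_iu_i\subseteq\cM_i$ for every $i\in I$.
\end{alphacor}

Following \cite{HJNS}, a \emph{Pinsker algebra} is a diffuse subalgebra that is maximal among those of entropy zero. We can identify the Pinsker algebras in general position. This extends the solution of the coarseness conjecture in \cite{HJK} to free products.

\begin{alphacor}\label{cor:Pinsker}
Let $\cM$ be as in Theorem \ref{thm:main}, and let $\cP\leq\cM$ satisfy $\cP\nprec\cM_i$ for all $i$. Then $\cP$ is a Pinsker algebra if and only if it is maximal amenable. In that case, $\cP$ contains every subalgebra of entropy zero that intersects it diffusely, and the $\cP$-$\cP$ bimodule $L^2(\cM)\ominus L^2(\cP)$ embeds into a multiple of $L^2(\cP)\otimes L^2(\cP)$.
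\end{alphacor}

The proof of Theorem \ref{thm:main} starts from the strategy of \cite{HJNS,HayesPT}: after collapse, two independent random matrix models of $\cM$ are almost conjugate on $\cQ$. For a free group factor, one finishes by using strongly convergent models and the exactness of $C^*_r(\F_d)$. Neither is available for general $\cM_i$. We therefore take two successive limits. First we freeze matrix approximations of the $\cM_i$ and conjugate them by random unitaries of growing size, so that strong convergence is needed only for GUE matrices. Then we let the approximations improve. This is possible because the concentration estimates do not depend on the frozen matrices.

The second limit loses control of operator norms. What survives is a family of projections $P_i$, recording the free factor in which a word begins, that commute with the right action. We call this structure a \emph{ping-pong bimodule} (Definition \ref{defn:pingpong}). It suffices for the conclusion, and we state this step separately because it needs no embeddability.

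\begin{alphathm}\label{thm:bimodule}
Let $\cM$ be a free product of countably many tracial $\mathrm{W}^*$-algebras $\cM_i$ with amalgamation over a finite-dimensional algebra, and let $\cQ\leq\cM$. Suppose that some ping-pong bimodule contains a tracial $\cQ$-central vector. Then for every nonzero projection $e\in\cQ'\cap\cM$, either $\cQ e$ has a nonzero amenable direct summand, or $\cQ e\prec\cM_i$ for some $i$.
\end{alphathm}

The use of Toeplitz algebras in its proof is inspired by the work of Dykema \cite{Dykema} and Ozawa \cite{Ozawa} on free products. The use of central states to locate subalgebras is in the spirit of Boutonnet and Carderi \cite{BCa}.

The paper is organized as follows. Section \ref{sec:background} fixes notation and states the results that we quote. We prove Theorem \ref{thm:bimodule} in Section \ref{sec:bimodule}. Section \ref{sec:models} constructs the random matrix models and establishes collapse. We prove Theorem \ref{thm:main} in Section \ref{sec:main} and the corollaries in Section \ref{sec:applications}. Section \ref{sec:remarks} discusses the hypotheses.

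\section{Background}\label{sec:background}

\subsection{Free Products and Intertwining}\label{subsec:free}

Throughout, $\cM$ is the free product of $(\cM_i)_{i\in I}$ over a finite-dimensional algebra $\cD$. We write $\tau$ for traces, normalized on matrix algebras, and $E_\cN$ for the trace-preserving conditional expectation onto $\cN$. For a finite tuple, $\norm{\by}_2^2=\sum_j\norm{y_j}_2^2$.

Fix a basis $\mathbf d$ of $\cD$ consisting of self-adjoint contractions. For each $i$, fix self-adjoint contractions $(x_{i,l})_{l\in\N}$ generating $\cM_i$. Let $\bx$ be the tuple consisting of $\mathbf d$ and all the $x_{i,l}$.

Let $\cA$ be the $*$-algebra obtained from $\cD$ by freely adjoining self-adjoint variables $t_{i,l}$. Let $\cA_i$ be the subalgebra generated by $\cD$ and $(t_{i,l})_l$. We call elements of $\cA$ \emph{polynomials}. Each can be written as an ordinary non-commutative polynomial in $\mathbf d$ and the $t_{i,l}$, and $p(\bx)$ denotes its value in $\cM$.

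An element $a\in\cA_i$ is \emph{centered} if $E_\cD(a(\bx))=0$. A \emph{reduced word} is a product $a_1\cdots a_n$ with $n\geq1$, $a_s\in\cA_{i_s}$ centered, and $i_s\neq i_{s+1}$. We say that it begins in $i_1$ and ends in $i_n$. The algebra $\cA$ is spanned by $\cD$ and the reduced words. Thus, for fixed $j\in I$, every polynomial has the form
\begin{equation}\label{eq:reduce}
p=b_0+\sum_s w_sb_s,\qquad b_s\in\cA_j,\quad w_s\text{ a reduced word not ending in }j.
\end{equation}
By freeness, $b_0(\bx)=E_{\cM_j}(p(\bx))$.

We use two facts about intertwining. Let $\cQ\leq\cM$ and let $e\in\cQ'\cap\cM$ be a nonzero projection. By \cite[Theorem 2.1 and Corollary 2.3]{Popa2006}, the following are equivalent, and they define $\cQ e\prec\cM_j$.
\begin{itemize}
\item There are projections $f\in\cQ$ and $f'\in\cM_j$, a normal unital $*$-homomorphism $\theta\colon f\cQ fe\to f'\cM_jf'$, and a nonzero partial isometry $v\in fe\cM f'$ with $yv=v\theta(y)$ for all $y\in f\cQ fe$.
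\item There is no sequence of unitaries $u_n\in\cQ$ with $\norm{E_{\cM_j}(au_neb)}_2\to0$ for all $a,b\in\cM$.
\end{itemize}
In particular, if $\cQ\nprec\cM_j$, then $\cQ$ is diffuse, $\cQ e\nprec\cM_j$ for every $e$, and no larger algebra intertwines into $\cM_j$. Second, by \cite[Theorem 1.1]{IPP}, if $\cN\leq f'\cM_jf'$ is diffuse, then $\cN'\cap f'\cM f'\subseteq\cM_j$.

\subsection{Microstate Spaces and $1$-Bounded Entropy}\label{subsec:entropy}

The \emph{law} of a tuple is the functional given by the traces of polynomials in it. Laws carry the topology of pointwise convergence. For a neighborhood $\cV$ of the law of $\bx$, let $\Gamma_n(\bx;\cV)$ be the set of tuples of self-adjoint $n\times n$ contractions with law in $\cV$. For a set $\Omega$ of $r$-tuples of matrices, let $K_\eps(\Omega)$ be the least cardinality of a set $\Omega_0$ of $r$-tuples such that each $\mathbf A\in\Omega$ satisfies $\norm{\mathbf A-W\bB W^*}_2<\eps$ for some $\bB\in\Omega_0$ and some unitary $W$.

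Let $\tilde\by$ be a sequence of self-adjoint contractions generating a diffuse algebra $\cQ\leq\cM$, and let $\mathrm{pr}_r$ be the projection onto its first $r$ coordinates. Then
\[
h(\cQ:\cM)=\sup_{r,\eps}\ \inf_{\cU}\ \limsup_{n\to\infty}\frac1{n^2}\log K_\eps\bigl(\mathrm{pr}_r\,\Gamma_n((\tilde\by,\bx);\cU)\bigr),
\]
where $\cU$ runs over neighborhoods of the law of $(\tilde\by,\bx)$. This does not depend on the generators or on the operator norm cutoff; see the appendices of \cite{Hayes2018,HJK}.

If the $\cM_i$ are embeddable, then so is $\cM$ \cite{BDJ}, and hence $h(\cQ:\cM)\geq0$. In that case we have the following properties from \cite{Hayes2018}, which are also listed in \cite[\S1.2]{HJNS}.
\begin{enumerate}
\item[(P1)] If $\cQ$ is diffuse and amenable, then $h(\cQ:\cM)=0$.
\item[(P2)] If $\cQ_1\cap\cQ_2$ is diffuse, then $h(\cQ_1\vee\cQ_2:\cM)\leq h(\cQ_1:\cM)+h(\cQ_2:\cM)$.
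\item[(P3)] If $\cP$ is a Pinsker algebra, then $L^2(\cM)\ominus L^2(\cP)$ embeds into a multiple of $L^2(\cP)\otimes L^2(\cP)$ as a $\cP$-$\cP$ bimodule. This is \cite[Theorem 3.8]{Hayes2018}, in the formulation of \cite{HJNS}.
\end{enumerate}

We will use entropy zero only through the next lemma.

\begin{lem}\label{lem:cover}
Suppose $h(\cQ:\cM)=0$. Let $\by=(y_1,\dots,y_r)$ be self-adjoint contractions in $\cQ$, and let $\bp$ be an $r$-tuple of self-adjoint polynomials with $\norm{\bp(\bx)-\by}_2<\eps$. For each $\eta>0$, there is an open neighborhood $\cV$ of the law of $\bx$ such that
\[
K_{2\eps}\bigl(\bp(\Gamma_n(\bx;\cV))\bigr)\leq e^{\eta n^2}\quad\text{for all large }n.
\]
\end{lem}

\begin{proof}
Extend $\by$ to a generating sequence $\tilde\by$. Choose an open neighborhood $\cU$ of the law of $(\tilde\by,\bx)$ with $K_\eps(\mathrm{pr}_r\Gamma_n((\tilde\by,\bx);\cU))\leq e^{\eta n^2}$ for large $n$. After shrinking $\cU$, every $(\tilde{\mathbf Y},\bX)$ with law in $\cU$ satisfies $\norm{\bp(\bX)-\mathrm{pr}_r\tilde{\mathbf Y}}_2<\eps$.

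Let $\kappa(t)=\max(-1,\min(t,1))$. Functional calculus by $\kappa$ is $\norm{\cdot}_2$-contractive and fixes each entry of $\tilde\by$. So there is a sequence $\mathbf q$ of self-adjoint polynomials such that the law of $(\kappa(\mathbf q(\bx)),\bx)$ lies in $\cU$. The law of $(\kappa(\mathbf q(\bX)),\bX)$ depends continuously on that of $\bX$, so it lies in $\cU$ whenever the law of $\bX$ lies in a suitable $\cV$. For such $\bX$, the tuple $\bp(\bX)$ is within $\eps$ of $\mathrm{pr}_r\Gamma_n((\tilde\by,\bx);\cU)$.
\end{proof}

\subsection{Concentration and Strong Convergence}

A GUE matrix of size $N$ has density proportional to $\exp(-N\Tr(G^2)/2)$. We use Gaussian concentration in the following form; see \cite{Ledoux}. Suppose that a centered Gaussian vector in a Euclidean space has covariance at most $\beta^{-1}$ times the identity. Then every real $L$-Lipschitz function $\phi$ of it satisfies
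\begin{equation}\label{eq:gauss}
\PP(|\phi-\E\phi|\geq\eps)\leq2\exp(-\beta\eps^2/2L^2).
\end{equation}

Let $\cS$ be the $\mathrm{C}^*$-algebra generated by a countable free semicircular family $(s_\alpha)$, with its faithful trace. Independent GUE matrices converge in law to $(s_\alpha)$ almost surely \cite[\S5.4]{AGZ}. The following theorem is the deep random matrix input.

\begin{thm}[Belinschi--Capitaine \cite{BC}]\label{thm:BC}
Let $G_\alpha$ and $G'_\alpha$ be independent GUE matrices of size $N$. Almost surely, for every non-commutative polynomial $P$,
\[
\lim_{N\to\infty}\norm{P((G_\alpha\otimes1)_\alpha,(1\otimes G'_\alpha)_\alpha)}=\norm{P((s_\alpha\otimes1)_\alpha,(1\otimes s_\alpha)_\alpha)}_{\cS\otimes_{\min}\cS}.
\]
\end{thm}

Thus, almost surely, these matrices define an injective $*$-homomorphism from $\cS\otimes_{\min}\cS$ into the quotient $\prod_NM_{N^2}(\C)/\bigoplus_NM_{N^2}(\C)$. Consequently, the limit superior of the norms is bounded by the limiting norm even for expressions that involve matrix coefficients of fixed size and continuous functional calculus.

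\section{Proof of Theorem \ref{thm:bimodule}}\label{sec:bimodule}

\subsection{Setup}

\begin{defn}\label{defn:pingpong}
A \emph{ping-pong bimodule} is a Hilbert space $\cH$ with a unital $*$-representation $\lambda\colon\cA\to B(\cH)$, a normal unital right action of $\cM$, and mutually orthogonal projections $(P_i)_{i\in I}$, such that:
\begin{enumerate}
\item the right action commutes with $\lambda(\cA)$ and with every $P_i$;
\item every $P_i$ commutes with $\lambda(\cD)$;
\item $(1-P_i)\lambda(a)(1-P_i)=0$ for every centered $a\in\cA_i$.
\end{enumerate}
A vector $\xi$ is \emph{tracial} if $\ip{\lambda(p)\xi,\xi}=\tau(p(\bx))$ for all $p\in\cA$.
\end{defn}

We do not assume that $\lambda$ comes from a representation of $\cM$. There is, however, a largest central projection $c\in\lambda(\cA)''$ such that $p(\bx)\mapsto\lambda(p)c$ extends to a normal $*$-homomorphism $\pi\colon\cM\to\lambda(\cA)''c$. Every tracial vector lies in $c\cH$. We call $\xi\in c\cH$ \emph{$\cQ$-central} if $\pi(y)\xi=\xi y$ for all $y\in\cQ$. Note that $\pi(\cM)$ commutes with every operator that commutes with $\lambda(\cA)$.

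Write $E_i=1-P_i$, and let
\[
\cK_j=\cH\ominus\overline{\operatorname{span}}\,\lambda(\cA_j)E_j\cH\subseteq P_j\cH.
\]
Let $k_j$ be the projection onto $\cK_j$. It commutes with $\lambda(\cA_j)$ and with the right action. Intuitively, $\cK_j$ consists of words whose first letter lies in the $j$th factor but cannot be reached by polynomials.

\begin{lem}\label{lem:vertex}
Let $j\in I$.
\begin{enumerate}
\item If $w$ is a reduced word that begins in $i$ and does not end in $j$, then $\lambda(w)\cK_j\subseteq P_i\cH\ominus\cK_i$.
\item With $p$ and $b_0$ as in \eqref{eq:reduce}, we have $k_j\lambda(p)k_j=\lambda(b_0)k_j$.
\item The closed span of $\lambda(\cA)\cK_j$ is invariant under $\lambda(\cA)$, the right action, and every $P_i$.
\end{enumerate}
\end{lem}

\begin{proof}
By Definition \ref{defn:pingpong}(3), a centered $a\in\cA_i$ maps $E_i\cH$ into $P_i\cH$. The image is orthogonal to $\cK_i$ by the definition of $\cK_i$. Since $P_i\cH\subseteq E_{i'}\cH$ for $i\neq i'$, part (1) follows by induction on the length of $w$. The space $P_i\cH\ominus\cK_i$ is orthogonal to $\cK_j$ for every $i$, which gives (2). Finally, by \eqref{eq:reduce}, the space in (3) is spanned by $\cK_j$ and the spaces $\lambda(w)\cK_j$ from (1). Each of these lies in the range of a single $P_i$, so the span is invariant under all the $P_i$. Its invariance under the two actions is clear.
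\end{proof}

We now consider separately the vectors that see some $\cK_j$ and those that see none. In the next two lemmas, $\xi$ is a tracial $\cQ$-central vector, $e\in\cQ'\cap\cM$ is a nonzero projection, and $\zeta=\pi(e)\xi$. Then $\zeta$ is $\cQ$-central, and $\norm{\zeta}=\norm{e}_2\neq0$.

\subsection{Intertwining into a Free Factor}

\begin{lem}\label{lem:intertwine}
If $k_j\lambda(p_0)\zeta\neq0$ for some $p_0\in\cA$, then $\cQ e\prec\cM_j$.
\end{lem}

\begin{proof}
Let $\cK\subseteq\cK_j$ be the closed span of the vectors $k_j\lambda(p)\zeta y$ with $p\in\cA$ and $y\in\cM$. It is invariant under $\lambda(\cA_j)$ and the right action. For $b\in\cA_j$, traciality of $\xi$ gives
\[
\norm{\lambda(b)k_j\lambda(p)\zeta y}\leq\norm{y}\,\norm{\lambda(bp)\zeta}\leq\norm{y}\,\norm{p(\bx)}\,\norm{b(\bx)}_2.
\]
Hence the action of $\cA_j$ on $\cK$ extends to a normal left action of $\cM_j$.

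Let $\cL$ be the closed span of $\lambda(\cA)\cK$. By Lemma \ref{lem:vertex}(2), for $p,q\in\cA$ and $\alpha,\beta\in\cK$,
\[
\ip{\lambda(p)\alpha,\lambda(q)\beta}=\ip{E_{\cM_j}(q(\bx)^*p(\bx))\alpha,\beta}.
\]
So $\lambda(p)\alpha\mapsto p(\bx)\otimes\alpha$ identifies $\cL$ with $L^2(\cM)\otimes_{\cM_j}\cK$. In particular, $\cL\subseteq c\cH$, and
\begin{equation}\label{eq:induced}
\ip{\pi(a)\alpha,\pi(b)\beta}=\ip{E_{\cM_j}(b^*a)\alpha,\beta}\qquad(a,b\in\cM,\ \alpha,\beta\in\cK).
\end{equation}
The projection onto $\cL$ commutes with $\lambda(\cA)$ and the right action. Thus the image $\zeta'$ of $\zeta$ under this projection is $\cQ$-central and satisfies $\pi(e)\zeta'=\zeta'$. It is nonzero, because $\zeta$ is not orthogonal to $\lambda(p_0^*)k_j\lambda(p_0)\zeta\in\cL$.

Suppose $\cQ e\nprec\cM_j$. Choose unitaries $u_n\in\cQ$ with $\norm{E_{\cM_j}(b^*u_nea)}_2\to0$ for all $a,b\in\cM$. A bounded $\norm{\cdot}_2$-null sequence in $\cM_j$ tends to zero strongly on $\cK$. Since $\beta u_n\in\cK$, equation \eqref{eq:induced} gives
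\[
|\ip{\pi(u_ne)\pi(a)\alpha,(\pi(b)\beta)u_n}|\leq\norm{E_{\cM_j}(b^*u_nea)\alpha}\,\norm{\beta}\to0.
\]
By linearity and density, $\ip{\pi(u_ne)\zeta',\zeta'u_n}\to0$. But this inner product equals $\norm{\zeta'}^2$ for every $n$, a contradiction.
\end{proof}

\subsection{Amenability at Infinity}

\begin{lem}\label{lem:amenable}
If $k_j\lambda(p)\zeta=0$ for all $j\in I$ and $p\in\cA$, then $\cQ e$ has a nonzero amenable direct summand.
\end{lem}

\begin{proof}
By Lemma \ref{lem:vertex}(3), the orthogonal complement of all the spaces $\lambda(\cA)\cK_j$ is again a ping-pong bimodule. It contains $\zeta$. Replacing $\cH$ by this subspace, we may assume that
\begin{equation}\label{eq:dense}
\overline{\operatorname{span}}\,\lambda(\cA_i)E_i\cH=\cH\qquad\text{for every }i\in I.
\end{equation}

We first place $\lambda(\cA)$ inside an injective von Neumann algebra that commutes with the right action. Let $\cD_1$ be the $\mathrm{C}^*$-algebra generated by $\lambda(\cD)$ and the $P_i$. It is a quotient of the tensor product of $\cD$ with an abelian $\mathrm{C}^*$-algebra, so it is nuclear. Let $\mathcal X$ be the closed span of the operators $\lambda(a)E_ib$, where $i\in I$, $a\in\cA_i$ is centered, and $b\in\cD_1$. For centered $a\in\cA_i$ and $a'\in\cA_{i'}$, Definition \ref{defn:pingpong} gives
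\[
P_{i'}\lambda(a)E_i=\delta_{i,i'}\lambda(a)E_i,\qquad
(\lambda(a)E_i)^*\lambda(a')E_{i'}=\delta_{i,i'}\,\lambda\bigl(E_\cD(a(\bx)^*a'(\bx))\bigr)E_i.
\]
Also, $da$ is centered for $d\in\cD$. Therefore $\cD_1\mathcal X\cD_1\subseteq\mathcal X$ and $\mathcal X^*\mathcal X\subseteq\cD_1$. In other words, $\mathcal X$ is a $\mathrm{C}^*$-correspondence over $\cD_1$, concretely represented on $\cH$. So $C^*(\cD_1,\mathcal X)$ is a quotient of the Toeplitz algebra of $\mathcal X$. The Toeplitz algebra of a correspondence over a nuclear $\mathrm{C}^*$-algebra is nuclear \cite[Theorem 7.2]{Katsura}. Hence $\cT=C^*(\cD_1,\mathcal X)''$ is injective; see \cite[Chapter 9]{BO}. It commutes with the right action, since its generators do.

We claim that $\lambda(\cA)\subseteq\cT$. Every $a\in\cA_i$ is the sum of an element of $\cD$ and a centered element, so $\lambda(a)E_i\in\cT$. If $T\in\cT'$ and $a,b\in\cA_i$, then
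\[
T\lambda(b)\,\lambda(a)E_i=\lambda(ba)E_iT=\lambda(b)T\,\lambda(a)E_i.
\]
By \eqref{eq:dense}, $T$ commutes with $\lambda(b)$, which proves the claim. In particular, $c\in\cT$ and $\pi(\cM)\subseteq c\cT c$.

Define $\Phi(T)=\ip{T\zeta,\zeta}$ for $T\in c\cT c$. For a unitary $u\in\cQ$,
\[
\Phi(\pi(u)^*T\pi(u))=\ip{T\zeta u,\zeta u}=\Phi(T).
\]
Thus $\Phi$ is $\pi(\cQ)$-central, and $\Phi\circ\pi$ restricts to a normal trace on $\cQ$. Let $z\in Z(\cQ)$ be the support of this trace, and identify $\cQ z$ with $\pi(\cQ z)$. For positive $T\in z\cT z$, the functional $y\mapsto\Phi(yT)$ on $\cQ z$ is positive and dominated by $\norm{T}\Phi$. Hence it equals $y\mapsto\Phi(y\Psi(T))$ for a unique positive $\Psi(T)\in\cQ z$. Extended linearly, $\Psi$ is a conditional expectation from $z\cT z$ onto $\cQ z$. Therefore $\cQ z$ is injective, that is, amenable.

Finally, $\pi(ez)\zeta=\zeta\neq0$. So $\cQ ez$ is a nonzero amenable direct summand of $\cQ e$.
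\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bimodule}]
For each $e$, either Lemma \ref{lem:intertwine} applies for some $j$, or Lemma \ref{lem:amenable} applies.
\end{proof}

\section{Random Matrix Models and Microstate Collapse}\label{sec:models}

From now on, we assume that every $\cM_i$ is embeddable.

\subsection{Construction of the Models}

By \cite[\S5.2 and Lemma 5.1]{HJNS}, there are matrix algebras $\MM_k=M_{n(k)}(\C)$, unital $*$-homomorphisms $\cD\to\MM_k$, and self-adjoint contractions $A^{(k)}_{i,l}\in\MM_k$ with the following property. For each $i$, the law of $(\mathbf d,(A_{i,l}^{(k)})_l)$ converges to that of $(\mathbf d,(x_{i,l})_l)$ as $k\to\infty$. After discarding finitely many $k$, we regard $\cD$ as a subalgebra of $\MM_k$.

Write $\cD=\bigoplus_bM_{r_b}(\C)$, and let $m_b=m_b(k)$ be the multiplicity of the $b$th summand in $\MM_k$. The ratio $r_bm_b/n(k)$ converges to the trace of the unit of that summand. So there is $\gamma>0$ such that
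\begin{equation}\label{eq:gamma}
\frac{m_b(k)}{r_b\,n(k)}\geq\gamma\qquad\text{for all }b\text{ and }k.
\end{equation}

Fix $k$. For $N\in\N$, put $n=n(k)N$ and identify $M_n(\C)$ with $\MM_k\otimes M_N(\C)$. The commutant of $\cD$ is $\bigoplus_b1_{r_b}\otimes M_{m_bN}(\C)$. Let
\[
G_i=\bigoplus_b1_{r_b}\otimes G_{i,b},\qquad\bG=(G_i)_{i\in I},
\]
where the $G_{i,b}$ are independent GUE matrices of size $m_bN$. Let $F$ be the distribution function of the semicircle law, and let $f(t)=\exp(2\pi\sqrt{-1}\,F(t))$. The function $f$ is $2$-Lipschitz and sends the semicircle law to Haar measure on the circle. Our random model $\bX$ for $\bx$ consists of $\mathbf d\otimes1$ and the matrices
\[
X_{i,l}=f(G_i)(A_{i,l}^{(k)}\otimes1)f(G_i)^*.
\]

To describe its limit as $N\to\infty$, expand in a $\tau$-orthonormal basis $(Y_{b,\nu})_\nu$ of the self-adjoint $m_b\times m_b$ matrices:
\[
G_{i,b}=\frac1{m_b}\sum_\nu Y_{b,\nu}\otimes G_{i,b,\nu}.
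\]
The $G_{i,b,\nu}$ are independent GUE matrices of size $N$. Replacing them by distinct free semicircular generators of $\cS$ turns $G_i$ into an element $g_i\in\MM_k\otimes\cS$ commuting with $\cD$. Put
\[
\cB_i=f(g_i)(\MM_k\otimes1)f(g_i)^*,\qquad\cC_k=C^*(\cB_i:i\in I).
\]
Let $\bx^{(k)}$ be the tuple in $\cC_k$ consisting of $\mathbf d$ and the elements $f(g_i)(A^{(k)}_{i,l}\otimes1)f(g_i)^*$. The trace on $\cC_k$ is faithful.

Let $\cE$ be the unital algebraic free product of copies of $\MM_k$ indexed by $I$. Define $\sigma_\bG\colon\cE\to M_n(\C)$ and $\sigma\colon\cE\to\cC_k$ by conjugating the $i$th copy by $f(G_i)$ and $f(g_i)$, respectively. For each $p\in\cA$, there is $\tilde p\in\cE$, independent of $N$, with $p(\bX)=\sigma_\bG(\tilde p)$ and $p(\bx^{(k)})=\sigma(\tilde p)$.

\begin{lem}\label{lem:models}
The models have the following properties.
\begin{enumerate}
\item For fixed $k$, almost surely $\tau(\sigma_\bG(a))\to\tau(\sigma(a))$ for all $a\in\cE$ as $N\to\infty$.
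\item The algebras $\cB_i$ are free over $\cD$. The law of $\bx^{(k)}$ converges to that of $\bx$ as $k\to\infty$.
\item Fix $k$, and let $\bG'$ be an independent copy of $\bG$. Almost surely, for all finite families $a_s,b_s\in\cE$, the operators $T_N\colon W\mapsto\sum_s\sigma_\bG(a_s)W\sigma_{\bG'}(b_s)$ on $L^2(M_n(\C))$ satisfy
\[
\limsup_{N\to\infty}\norm{T_N}\leq\norm[\Big]{\sum_s\sigma(a_s)\otimes\sigma(b_s)^\op}_{\cC_k\otimes_{\min}\cC_k^\op}.
\]
\item For each finite tuple $\bp$ of polynomials there is $L>0$, independent of $k$ and $N$, with the following property. For every real function $\phi$ that is $1$-Lipschitz for $\norm{\cdot}_2$,
\[
\PP\bigl(|\phi(\bp(\bX))-\E\phi(\bp(\bX))|\geq\eps\bigr)\leq2\exp(-\gamma n^2\eps^2/2L^2).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) This follows from convergence in law of the GUE matrices. Their norms are almost surely bounded, so we may approximate $f$ uniformly by polynomials.

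(2) The matrix $f(G_{i,b})$ is invariant in distribution under unitary conjugation, and its empirical spectral measure converges to Haar measure. By using the same eigenvectors and matching the eigenvalues in order, we can couple it with a Haar unitary so that the difference tends to zero in $\norm{\cdot}_2$ in probability. We may therefore compute the limit in (1) using independent Haar unitaries from the commutant of $\cD$. Conjugates of $\MM_k\otimes1$ by such unitaries are asymptotically free over $\cD$ by \cite[Theorem 3.9]{BDJ}; see also \cite[Theorem 5.10]{HJNS}. Hence the $\cB_i$ are free over $\cD$.

In a free product over $\cD$, each mixed moment is obtained from finitely many $\cD$-valued moments of the factors by algebraic operations in $\cD$, followed by the trace. These $\cD$-valued moments converge as $k\to\infty$, and so does the trace on $\cD$. This proves the second assertion.

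(3) Under the usual identification of $L^2(M_n(\C))$ with $\C^n\otimes\C^n$, we have $T_N=\sum_s\sigma_\bG(a_s)\otimes\sigma_{\bG'}(b_s)^{\mathsf T}$. The transposes of the matrices $G'_{i,b,\nu}$ are again independent GUE matrices. Let $\theta$ be the anti-automorphism of $\MM_k\otimes\cS$ that transposes $\MM_k$ and fixes each semicircular generator. By Theorem \ref{thm:BC} and the remark following it,
\[
\limsup_N\norm{T_N}\leq\norm[\Big]{\sum_s\sigma(a_s)\otimes\theta(\sigma(b_s))}_{\min}.
\]
Since $\theta$ identifies $\cC_k^\op$ with $\theta(\cC_k)$, this is the required bound.

(4) The tuple $\bp(\bX)$ depends on finitely many $G_i$. For self-adjoint matrices, $\norm{f(G)-f(G')}_2\leq2\norm{G-G'}_2$, and all the $A^{(k)}_{i,l}$ are contractions. So $\bG\mapsto\bp(\bX)$ is $L$-Lipschitz for $\norm{\cdot}_2$, with $L$ depending only on $\bp$. The density of $G_i$ is proportional to $\exp(-\frac12\sum_bm_bN\Tr G_{i,b}^2)$. By \eqref{eq:gamma},
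\[
\sum_bm_bN\Tr G_{i,b}^2\geq\gamma n\sum_br_b\Tr G_{i,b}^2=\gamma n^2\norm{G_i}_2^2.
\]
Now apply \eqref{eq:gauss} with $\beta=\gamma n^2$.
\end{proof}

\subsection{Microstate Collapse}

The first half of the next proof is the collapse argument of \cite[Proposition 3.3]{HJNS}, applied to unitary orbits as in \cite{HayesPT}. Here it must be run at a fixed $k$, although $\bx^{(k)}$ only approximates $\bx$ in law. This is possible because the constants in Lemma \ref{lem:models}(4) do not depend on $k$.

\begin{prop}\label{prop:collapse}
Suppose $h(\cQ:\cM)=0$, and let $\by$, $\bp$, and $\eps$ be as in Lemma \ref{lem:cover}. For every sufficiently large $k$, there is a state $\varphi$ on $\cC_k\otimes_{\min}\cC_k^\op$ such that $\varphi(a\otimes1)=\varphi(1\otimes a^\op)=\tau(a)$ for all $a\in\cC_k$, and
\begin{equation}\label{eq:central}
\sum_{j=1}^r\varphi\Bigl(\bigl(p_j(\bx^{(k)})\otimes1-1\otimes p_j(\bx^{(k)})^\op\bigr)^2\Bigr)\leq(8\eps)^2.
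\end{equation}
\end{prop}

\begin{proof}
Let $L$ be given by Lemma \ref{lem:models}(4), and put $\eta=\gamma\eps^2/4L^2$. Let $\cV$ be given by Lemma \ref{lem:cover} for this $\eta$. By Lemma \ref{lem:models}(2), the law of $\bx^{(k)}$ lies in $\cV$ for all large $k$. Fix such a $k$.

For a matrix tuple $\bB$, define the random variable
\[
\Delta_\bB=\min_{W\text{ unitary}}\norm{\bp(\bX)-W\bB W^*}_2.
\]
It is a $1$-Lipschitz function of $\bp(\bX)$, so
\begin{equation}\label{eq:tail}
\PP(|\Delta_\bB-\E\Delta_\bB|\geq\eps)\leq2e^{-2\eta n^2}.
\end{equation}
By Lemma \ref{lem:models}(1), for large $N$ the event $\bX\in\Gamma_n(\bx;\cV)$ has probability at least $1/2$. By Lemma \ref{lem:cover}, this event is covered by at most $e^{\eta n^2}$ events of the form $\{\Delta_\bB<2\eps\}$. So for each large $N$, some deterministic $\bB$ satisfies
\[
\PP(\Delta_\bB<2\eps)\geq\tfrac12e^{-\eta n^2}>2e^{-2\eta n^2}.
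\]
Comparing with \eqref{eq:tail}, we get $\E\Delta_\bB<3\eps$, and hence $\PP(\Delta_\bB\geq4\eps)\leq2e^{-2\eta n^2}$.

Let $\bX'$ be the model built from an independent copy $\bG'$ of $\bG$. By the Borel--Cantelli lemma, almost surely, for all large $N$ there is a unitary $W_N$ with
\begin{equation}\label{eq:conjugate}
\norm{\bp(\bX)W_N-W_N\bp(\bX')}_2<8\eps.
\end{equation}
Fix an outcome for which this holds, Lemma \ref{lem:models}(1) holds for both $\bG$ and $\bG'$, and Lemma \ref{lem:models}(3) holds. For a free ultrafilter $\omega$ on $\N$, define a unital positive functional on $\cE\otimes\cE^\op$ by
\[
a\otimes b^\op\mapsto\lim_{N\to\omega}\tau\bigl(W_N^*\sigma_\bG(a)W_N\sigma_{\bG'}(b)\bigr).
\]
By Lemma \ref{lem:models}(3), it factors through $\sigma\otimes\sigma^\op$ and is continuous for the minimal tensor norm. It therefore defines a state $\varphi$ on $\cC_k\otimes_{\min}\cC_k^\op$. Both marginals of $\varphi$ equal $\tau$, by Lemma \ref{lem:models}(1) and the unitarity of $W_N$. Finally, \eqref{eq:central} follows from \eqref{eq:conjugate}.
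\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Construction of the Bimodule}

\begin{prop}\label{prop:bimodule}
If $\cQ\leq\cM$ is diffuse and $h(\cQ:\cM)=0$, then some ping-pong bimodule contains a tracial $\cQ$-central vector.
\end{prop}

\begin{proof}
Let $(y_j)_{j\in\N}$ be $\norm{\cdot}_2$-dense in the set of self-adjoint contractions of $\cQ$. For each $m$, choose self-adjoint polynomials $\bp^{(m)}=(p^{(m)}_j)_{j\leq m}$ with
\[
\norm{\bp^{(m)}(\bx)-(y_1,\dots,y_m)}_2<1/m.
\]
Choose $k(m)\geq m$ so large that Proposition \ref{prop:collapse} provides a state $\varphi_m$ for $\bp^{(m)}$ and $\eps=1/m$. By Lemma \ref{lem:models}(2), we may also require that
\begin{equation}\label{eq:compare}
\norm{p_j^{(l)}(\bx^{(k(m))})-p_j^{(m)}(\bx^{(k(m))})}_2<\frac1l+\frac1m\qquad(j\leq l\leq m).
\end{equation}

Fix $m$ for the moment, and write $k=k(m)$. Represent $\cC_k$ faithfully on $L^2(\cC_k)$. Let $P_i^{(m)}$ be the projection onto the closed span of the alternating products of elements of the spaces $\cB_{i'}\ominus\cD$ whose first factor lies in $\cB_i\ominus\cD$. By freeness over $\cD$, these projections are mutually orthogonal and commute with left multiplication by $\cD$. They also satisfy
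\begin{equation}\label{eq:compress}
(1-P_i^{(m)})\,a\,(1-P_i^{(m)})=E_\cD(a)(1-P_i^{(m)})\qquad(a\in\cB_i).
\end{equation}
Since $\varphi_m$ is a state on the \emph{minimal} tensor product, it extends to a state on
\[
B(L^2(\cC_k))\otimes_{\min}\cC_k^\op.
\]
Let $(\cH_m,\xi_m)$ be the GNS space and cyclic vector of this extension. On $\cH_m$, the right action of $\cC_k$ commutes with the left action of $\cC_k$ and with every $P_i^{(m)}$.

Now let $\cH_\omega$ be the Hilbert space ultraproduct of the $\cH_m$ along a free ultrafilter, and let $\xi$ be the class of $(\xi_m)$. For $p\in\cA$, the sequence $p(\bx^{(k(m))})$ is bounded in norm. Its left and right actions define operators $\lambda(p)$ and $\rho(p)$ on $\cH_\omega$. The sequences $(P_i^{(m)})_m$ define mutually orthogonal projections $P_i$ commuting with $\lambda(\cD)$ and $\rho(\cA)$. If $a\in\cA_i$ is centered, then $E_\cD(a(\bx^{(k)}))\to0$ in the finite-dimensional algebra $\cD$. So \eqref{eq:compress} gives $(1-P_i)\lambda(a)(1-P_i)=0$. By Lemma \ref{lem:models}(2),
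\[
\ip{\lambda(p)\xi,\xi}=\ip{\rho(p)\xi,\xi}=\tau(p(\bx))\qquad(p\in\cA).
\]

Let $\cH$ be the closed span of the vectors $T\rho(q)\xi$, where $q\in\cA$ and $T$ belongs to the algebra generated by $\lambda(\cA)$ and the $P_i$. For $p\in\cA$,
\[
\norm{\rho(p)T\rho(q)\xi}\leq\norm{T}\,\norm{q(\bx)}\,\norm{p(\bx)}_2.
\]
Hence $\rho$ extends to a normal right action of $\cM$ on $\cH$. Thus $\cH$ is a ping-pong bimodule, and $\xi$ is tracial.

It remains to check centrality. Fix $j\leq l$. By \eqref{eq:central}, \eqref{eq:compare}, and the fact that both marginals of $\varphi_m$ are traces,
\[
\norm{\lambda(p_j^{(l)})\xi-\rho(p_j^{(l)})\xi}\leq\lim_{m\to\infty}\Bigl(\frac8m+\frac2l+\frac2m\Bigr)=\frac2l.
\]
For every $a\in\cM$, we have $\norm{\pi(a)\xi}=\norm{\xi a}=\norm{a}_2$. Letting $l\to\infty$ gives $\pi(y_j)\xi=\xi y_j$. By density, $\xi$ is $\cQ$-central.
\end{proof}

\subsection{Conclusion of the Proof}

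\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion follows from Proposition \ref{prop:bimodule} and Theorem \ref{thm:bimodule}.

For the second, suppose $\cQ\nprec\cM_i$ for all $i$, so that $\cQ$ is diffuse. If $\cQ$ is amenable, then $h(\cQ:\cM)=0$ by (P1). Conversely, suppose $h(\cQ:\cM)=0$, and let $z$ be the largest central projection of $\cQ$ with $\cQ z$ amenable. If $z\neq1$, the first assertion applied to $e=1-z$ gives $\cQ e\prec\cM_i$ for some $i$, a contradiction.
\end{proof}

\section{Applications}\label{sec:applications}

To pass from intertwining to conjugacy, we use a standard argument that goes back to \cite{IPP}.

\begin{lem}\label{lem:conjugate}
Let $\cQ\leq\cM$ be diffuse, and let $e\in\cQ'\cap\cM$ be a projection with $\cQ e\prec\cM_i$. Suppose that $\cM_i$ is a $\mathrm{II}_1$ factor. Then there is a nonzero partial isometry $V\in\cM$ with
\[
VV^*\in\cQ'\cap\cM,\qquad VV^*\leq e,\qquad V^*\cQ V\subseteq\cM_i.
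\]
\end{lem}

\begin{proof}
Take $f$, $\theta$, and $v$ as in \S\ref{subsec:free}. Then $vv^*=fz$ for a projection $z\in\cQ'\cap\cM$ with $z\leq e$. The range of $\theta$ is diffuse and commutes with $v^*v$. So $v^*v\in\cM_i$, and hence $v^*\cQ v\subseteq\cM_i$.

In a finite von Neumann algebra, every projection is a sum of monic projections \cite[\S8.2]{KR}. Replace $f$ by a monic subprojection $f_0$ with $f_0z\neq0$, and replace $v$ by $f_0v$. We then have partial isometries $w_1,\dots,w_n\in\cQ$ with $w_l^*w_l=f$ and $z'=\sum_lw_lw_l^*$ a central projection of $\cQ$. Since $n\tau(v^*v)=\tau(z'z)\leq1$, the factor $\cM_i$ contains partial isometries $v_1,\dots,v_n$ with orthogonal ranges and $v_l^*v_l=v^*v$. Put $V=\sum_lw_lvv_l^*$. Then $VV^*=z'z$, and
\[
V^*yV=\sum_{l,m}v_l\,(v^*w_l^*yw_mv)\,v_m^*\in\cM_i\qquad(y\in\cQ).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PT}]
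Let $\cQ_1$ and $\cQ_2$ be amenable with diffuse intersection, and put $\cQ=\cQ_1\vee\cQ_2$. By (P1) and (P2), $h(\cQ:\cM)=0$.

(1) Since $\cQ_1\nprec\cM_i$, we have $\cQ\nprec\cM_i$ for all $i$. So $\cQ$ is amenable by Theorem \ref{thm:main}.

(2) Suppose that $\cQ$ is not amenable. Choose a nonzero central projection $e\in\cQ$ such that $\cQ e$ has no nonzero amenable direct summand. By Theorem \ref{thm:main}, $\cQ e\prec\cM_i$ for some $i$. If $\cM_i$ were amenable, then $\cQ e$ would have a nonzero amenable corner, and hence a nonzero amenable direct summand. So $\cM_i$ is a $\mathrm{II}_1$ factor with the Peterson--Thom property.

Take $V$ from Lemma \ref{lem:conjugate}, and put $f=V^*V\in\cM_i$. The algebras $V^*\cQ_1V$ and $V^*\cQ_2V$ are amenable subalgebras of $f\cM_if$ with diffuse intersection, and they generate $V^*\cQ V$. If $f\neq1$, add to both the same diffuse abelian subalgebra of $(1-f)\cM_i(1-f)$. The Peterson--Thom property of $\cM_i$ now shows that $V^*\cQ V$ is amenable. This algebra is isomorphic to a nonzero direct summand of $\cQ e$, a contradiction.
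\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Kurosh}]
Let $z_0$ be the largest central projection of $\cQ$ with $\cQ z_0$ amenable. Choose a maximal family of nonzero partial isometries $V_\alpha$, together with indices $i(\alpha)\in I$, such that:
\begin{itemize}
\item the $V_\alpha V_\alpha^*$ are mutually orthogonal projections in $\cQ'\cap\cM$ below $1-z_0$;
\item $V_\alpha^*\cQ V_\alpha\subseteq\cM_{i(\alpha)}$ for every $\alpha$.
\end{itemize}
By Theorem \ref{thm:main} and Lemma \ref{lem:conjugate}, these projections sum to $1-z_0$.

Fix $i$. The projections $V_\alpha^*V_\alpha$ with $i(\alpha)=i$ have total trace at most $1$. After multiplying each $V_\alpha$ on the right by a unitary in the factor $\cM_i$, we may assume that they are mutually orthogonal. Let $V_i$ be the sum of these $V_\alpha$, put $z_i=V_iV_i^*$, and extend $V_i$ to a unitary $u_i\in\cM$ with $z_iu_i=V_i$. We have $V_\alpha^*\cQ V_\beta=0$ for $\alpha\neq\beta$, so $u_i^*\cQ z_iu_i=V_i^*\cQ V_i\subseteq\cM_i$.
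\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Pinsker}]
No algebra containing $\cP$ intertwines into any $\cM_i$. By Theorem \ref{thm:main}, such an algebra has entropy zero if and only if it is amenable. So the two maximality conditions coincide. If they hold, and $\cQ$ has entropy zero and meets $\cP$ diffusely, then $h(\cP\vee\cQ:\cM)=0$ by (P2). Hence $\cQ\subseteq\cP$. The last assertion is (P3).
\end{proof}

\section{Further Remarks}\label{sec:remarks}

\subsection{Diffuse Amalgams}\label{subsec:diffuse}

The failure of Theorem \ref{thm:main} for diffuse $\cD$ is easy to see, since $\cD\,\overline\otimes\,L(\F_2)$ has entropy zero when $\cD$ is diffuse abelian. The following example shows that the statement about amenable subalgebras also fails.

\begin{prop}
There is a free product $\cM=\cM_1*_\cD\cM_2$, with $\cM_1$ and $\cM_2$ embeddable and $\cD$ diffuse abelian, that contains amenable subalgebras $\cQ_1$ and $\cQ_2$ such that $\cQ_1\cap\cQ_2\nprec\cM_i$ for $i=1,2$ and $\cQ_1\vee\cQ_2$ is not amenable.
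\end{prop}

\begin{proof}
Let $B$ be the free abelian group on generators $(b_n)_{n\in\Z}$. Let $H_1=B\rtimes\ip{s}$, where $sb_ns^{-1}=b_{n+1}$. Let
\[
H_2=\ip{b_n:n\neq0}\times\F(b_0,r)\supseteq B,
\]
where $\F(b_0,r)$ is the free group on $b_0$ and a new letter $r$. The group $H_1$ is amenable and $H_2$ is residually finite, so their von Neumann algebras are embeddable. Put $\cM_i=L(H_i)$ and $\cD=L(B)$, so that $\cM=L(H_1*_BH_2)$.

The element $t=rs$ satisfies $tb_nt^{-1}=b_{n+1}$ for $n\neq-1$. Hence, for $j\geq0$,
\[
t^jb_0t^{-j}=b_j,\qquad t^{-j}b_{-1}t^j=b_{-1-j}.
\]
It follows that the conjugates of $b_0$ by powers of $t$ commute with one another, and likewise for $b_{-1}$. Thus $\ip{t,b_0}$ and $\ip{t,b_{-1}}$ are metabelian. Let $\cQ_1$ and $\cQ_2$ be their von Neumann algebras.

Both algebras contain the powers of $t$. The element $t$ is cyclically reduced of length two in the amalgam, so $gt^ng'\notin H_i$ for fixed $g,g'$ and large $n$. Therefore $\cQ_1\cap\cQ_2\nprec\cM_i$. On the other hand, $\cQ_1\vee\cQ_2$ contains $b_0$ and $tb_{-1}t^{-1}=rb_0r^{-1}$, which generate a free group of rank two.
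\end{proof}

\subsection{The Role of Embeddability}

If some $\cM_i$ is not embeddable, then $h(\cQ:\cM)=-\infty$ for every $\cQ$, so entropy cannot distinguish between subalgebras. Corollary \ref{cor:PT} still makes sense in that setting, and Theorem \ref{thm:bimodule} still applies. To remove the hypothesis, it would therefore suffice to construct, without matrices, a ping-pong bimodule with a tracial vector that is central for both $\cQ_1$ and $\cQ_2$. We do not know how to do this.

\end{document}
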